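\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\T}{\mathbf T}
\newcommand{\X}{\mathcal X}
\newcommand{\TT}{\mathcal T}
\newcommand{\PP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\step}[1]{\smallskip\underline{Step #1}. }

\begin{document}

\title[A global KAM theorem]{A global KAM theorem for analytic integrable systems with arbitrary singularities}
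\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, after a finitely differentiable perturbation of size $\eps$, the invariant tori of a real-analytic integrable system fill any compact part of its phase space up to a set of measure $O(\eps^a)$, with $a>0$. No assumption is made on the type of the singular fibers, and the phase space may be a Poisson manifold of non-constant rank. The only condition on the Hamiltonian is R\"ussmann's, which is also necessary. Normal forms near the singularities are replaced by the logarithmic structure of the periods, together with a sublevel estimate for polynomials in subanalytic functions and their logarithms. We deduce a KAM theorem for arbitrarily degenerate stable equilibria.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The KAM theorem is the main tool for studying perturbations of integrable systems. It is usually stated in one action-angle chart, away from the singular fibers. In this paper we prove a quantitative KAM theorem on the whole phase space of an analytic integrable system, whatever its singularities.

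\smallskip

Let $(M,\Pi)$ be a connected real-analytic Poisson manifold of dimension $n$ and maximal rank $2r>0$. We put $s:=n-r$ and $\X_f:=\{\cdot\,,f\}$. An \emph{analytic integrable system} is an analytic map $F=(f_1,\dots,f_s):M\to\R^s$ whose components are in involution and generically independent. Its singular set is
$$
 \Sigma:=\{df_1\wedge\dots\wedge df_s=0\}\cup\{\Pi^r=0\}.
$$
We call the system \emph{proper} if $F$ is a proper map to an open set $V\subset\R^s$ and $F(\Sigma)$ has measure zero. On a symplectic manifold the last condition follows from Sard's theorem. In particular, every analytic integrable system on a compact symplectic manifold is proper.

A connected component of a fiber of $F$ which misses $\Sigma$ is a torus $\T^r=\R^r/\Z^r$, called a \emph{Liouville torus}. If an analytic function $H$ is in involution with $f_1,\dots,f_s$, its flow on this torus is linear, with a frequency vector $\nu\in\R^r$. We say that $H$ is \emph{non-degenerate} if there is no open family of Liouville tori on which $\nu$ stays in a fixed hyperplane through the origin. This is R\"ussmann's condition. It is implied both by Kolmogorov's condition and by the isoenergetic condition.

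\smallskip

On a compact set of Liouville tori, the effect of a perturbation of size $\eps$ is well understood. Under Kolmogorov's condition, the invariant tori fill this set up to measure $O(\sqrt\eps)$ \cite{Nei,Po}. For R\"ussmann's condition see \cite{Ru,Se}, and for the gluing of the resulting conjugacies over several charts see \cite{BCFT}. By exhaustion, the measure left uncovered in a compact region containing singular fibers also tends to zero with $\eps$. This argument gives no rate, because the charts, the periods and the twist may all degenerate at the singular fibers. The problem is to decide whether the power law survives.

Earlier work on this problem concerns particular singularities. Kolmogorov's condition has been verified near focus-focus and hyperbolic fibers \cite{Kn,Z1,Z2}; see also the survey \cite[\S11]{Z3}. For the separatrices of pendulum type which arise at simple resonances, tori are constructed in \cite{MNT}. The closest work to ours is that of Biasco and Chierchia \cite{BC1,BC2}, who control the action-angle variables and the twist up to such separatrices, and obtain precise measure estimates. These methods start from a description of the singularity. No such description exists in general, although degenerate singularities occur in a stable way as soon as there are two degrees of freedom \cite[\S4]{Z3}.

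We solve the problem for all proper analytic systems. Volumes and norms are taken with respect to a fixed Riemannian metric.

\begin{thm}\label{thm:main}
For every $n$ there is an integer $\ell$ with the following property. Let $F$ be a proper analytic integrable system on an $n$-dimensional Poisson manifold $(M,\Pi)$, and let $H$ be an analytic function in involution with the components of $F$.

Suppose that $H$ is non-degenerate and let $K\subset M$ be compact. Then there are $a,C>0$ such that, whenever $\|P\|_{C^\ell}\le\eps$, there exist a compact union $E$ of Liouville tori and a Poisson diffeomorphism $\Psi$ of $M$, of class $C^1$, satisfying:
\begin{enumerate}
\item For every Liouville torus $T\subset E$, the torus $\Psi(T)$ is invariant under the flow of $H+P$, which is conjugate on it to a linear flow with Diophantine frequencies;
\item $\|\Psi-\id\|_{C^1}\le C\eps^a$;
\item $\vol\big(K\setminus\Psi(E)\big)\le C\eps^a$.
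\end{enumerate}

Suppose instead that $H$ is degenerate. Then there are a non-empty open set $O\subset M$ and smooth functions $P_j$, tending to zero with all their derivatives, such that no invariant $r$-torus of $H+P_j$ carrying a minimal flow meets $O$.
\end{thm}

The exponent $a$ depends on the system, and we do not compute it. Example \ref{ex} shows that it admits no uniform positive lower bound, and that the theorem fails for smooth systems. The second assertion is Sevryuk's observation \cite{Se}, transferred to Poisson manifolds.

\smallskip

The proof of the first assertion has four parts. Their common aim is to show that everything degenerates at most polynomially in the distance $\delta$ to a suitable set of bad values of $F$.

\smallskip

(a) The periods of the system are integrals of subanalytic forms over subanalytic families of loops. By a theorem of Comte, Lion and Rolin, they are polynomials in subanalytic functions and their logarithms (proposition \ref{prp:periods}). A similar description of Abelian integrals was used by Varchenko \cite{Va} to bound their number of zeros.

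\smallskip

(b) Uniformizing the periods gives angle coordinates, as in \cite{Du} and, for Poisson manifolds, \cite{LMV}. We show that they extend to a complex domain whose size is a power of $\delta$ (proposition \ref{prp:angles}). Gronwall's inequality would give an exponentially small size. We use instead the fact that transition times between flow boxes add up.

\smallskip

(c) The non-degeneracy of the frequencies is measured by a Wronskian. It is in general not subanalytic, so {\L}ojasiewicz's inequality does not apply to it. We prove that its sublevel sets nevertheless have polynomially small measure (theorem \ref{thm:sublevel}).

\smallskip

(d) The remaining tori are grouped into disjoint thin tubes, and a local KAM theorem with polynomial dependence on the data is applied in each of them (theorem \ref{thm:tubes}).

\medskip

The paper is organized as follows. Section \ref{sec:log} contains the sublevel estimate, and Section \ref{sec:tori} the estimates on the unperturbed system. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}, where we also give an application to equilibria and a counterexample. The local KAM theorem is proved in the appendix.

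Distances in $\R^s$ and $\C^s$ refer to the maximum norm, and $|Y|$ is the Lebesgue measure of $Y\subset\R^s$.

\section{Sublevel sets of logarithmic functions}\label{sec:log}

In this section we recall the facts from subanalytic geometry which we need, and we prove the estimate which replaces {\L}ojasiewicz's inequality.

\subsection{Tame and logarithmic functions}
We say \emph{tame} for globally subanalytic. Tame sets and maps are stable under first-order definitions, in particular under taking images, closures, suprema and derivatives. The restriction of an analytic map to a compact semianalytic set is tame. The following facts can be found in \cite{DM} and, for (T3), in \cite{YC}.
\begin{enumerate}
\item[(T1)] A tame set has finitely many connected components, which are tame. A tame function on an open set is analytic outside a closed nowhere dense tame subset.
\item[(T2)] A tame function of one variable $\delta>0$ is $O(\delta^{-A})$ as $\delta\to0$, for some $A$. If $f,g$ are continuous tame functions on a compact tame set and $g^{-1}(0)\subset f^{-1}(0)$, then $|f|^A\le C|g|$ for some $A,C$ ({\L}ojasiewicz).
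\item[(T3)] In a $d$-dimensional analytic manifold, the $\delta$-neighborhood of a compact tame set with empty interior has volume $O(\delta)$.
\item[(T4)] The target of a continuous tame map has a finite tame partition, over each piece of which the map is tamely homeomorphic to the projection of a product (Hardt).
\end{enumerate}
A function is \emph{constructible} if it is a polynomial in tame functions and in logarithms of positive tame functions. We will use the following theorem \cite{CLR}, \cite[Th.\ 1.3]{CM}.
\begin{enumerate}
\item[(T5)] If $g$ is tame on $U\times[0,1]$ and $g(c,\cdot)$ is integrable for every $c\in U$, then $c\mapsto\int_0^1g(c,y)\,dy$ is constructible.
\end{enumerate}

\begin{defn}
Let $U\subset\R^s$ be a bounded open tame set. A function on $U$ is \emph{logarithmic} if it is a polynomial in $\log h_1,\dots,\log h_k$, where the functions $h_i>0$ and the coefficients are tame and analytic on $U$.
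\end{defn}

Logarithmic functions form an algebra which is stable under differentiation. By (T1), a constructible function is logarithmic outside a closed nowhere dense tame set.

For $0<\delta\le1/2$ we put $U_\delta:=\{c\in U\mid\dist(c,\p U)\ge\delta\}$. A quantity which depends on $\delta$ is called \emph{moderate} if it is bounded by $\delta^{-A}$, with $A$ independent of $\delta$. A radius is called moderate if it is at least $\delta^A$. If $g$ is continuous and tame on $U$, then $\sup_{U_\delta}|g|$ is moderate, by (T2). Applying this to the coefficients, to $h_i$ and to $1/h_i$, we see that a logarithmic function and each of its derivatives are moderate on $U_\delta$.

\subsection{The theorem}

\begin{thm}\label{thm:sublevel}
Let $W$ be a logarithmic function on a connected bounded open tame set $U\subset\R^s$. If $W$ is not identically zero, there exist $b,C>0$ such that
$$
 \big|\{c\in U\mid |W(c)|<t\}\big|\le Ct^b\qquad\hbox{for all }t>0.
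$$
\end{thm}

The function $1+x\log y$ on $(0,1)^2$, which vanishes along $y=e^{-1/x}$, shows that the zero set of $W$ need not be tame. The proof uses the following form of Pyartli's lemma \cite{Py}.

\begin{lemma}\label{lem:pyartli}
Let $m\ge1$ and $L\ge1$. Let $g$ be a function on a cube of $\R^s$ of side at most $1$, such that $\|g\|_{C^{m+1}}\le L$ and $\max_{|\beta|\le m}|\p^\beta g|\ge1/L$ at every point. Then
$$
 \big|\{|g|<t\}\big|\le C(s,m)\,L^{2s+1}t^{1/m}.
$$
\end{lemma}
\begin{proof}
We may assume that $t<1/(2L)$. Every partial derivative of order $l\le m$ is a linear combination of the derivatives $\p_v^l$, with $v$ in a fixed finite set of unit vectors. We can therefore cut the cube into $O(L^{2s})$ cubes, on each of which either $|g|\ge1/(2L)$, or $|\p_v^lg|\ge1/(CL)$ for one such $v$ and one $l$ with $1\le l\le m$. Cubes of the first kind miss $\{|g|<t\}$.

In a cube of the second kind, suppose that $\{|g|<t\}$ meets a line of direction $v$ in a set of length $\lambda>0$. This set contains $l+1$ points at mutual distances at least $\lambda/(2l)$. Their divided difference shows that $1/L\le Ct\lambda^{-l}$, so that $\lambda\le C(Lt)^{1/m}$. We conclude by Fubini's theorem.
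\end{proof}

\begin{proof}[Proof of theorem \ref{thm:sublevel}]
We first embed $W$ in a finite-dimensional space of functions, whose jets are governed by a tame matrix.

\step1 Let $\PP$ be the space of real polynomials in $y_1,\dots,y_k$ of degree at most $d$, and let $T_z$ be the translation $q\mapsto q(\cdot+z)$ of $\PP$. For suitable $d$ we have $W(c)=q_c(z(c))$, where $z:=(\log h_1,\dots,\log h_k)$ and $c\mapsto q_c$ is a tame analytic map from $U$ to $\PP$. For $u\in\PP^*$, put
$$
 W_u(c):=\langle u,T_{z(c)}q_c\rangle,\qquad N:=\{u\in\PP^*\mid W_u\equiv0\}.
$$
Then $W=W_e$, where $e$ is evaluation at $0$, and $e\notin N$. The operators
$$
 \nabla_i:=\frac{\p}{\p c_i}+\sum_{j=1}^k\frac{\p_ih_j}{h_j}\,\frac{\p}{\p y_j}
$$
preserve tame analytic maps from $U$ to $\PP$, and
\begin{equation}\label{eq:jets}
 \p^\beta W_u(c)=\langle T_{z(c)}^*u,\nabla^\beta q_c\rangle.
\end{equation}
Fix $c_*\in U$. The functions $W_u$ are analytic and $\PP^*$ has finite dimension. Hence there is an $m\ge1$ such that the $m$-jet of $W_u$ at $c_*$ vanishes only for $u\in N$. Let $G(c)$ be the linear map
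$$
 v\mapsto\big(\langle v,\nabla^\beta q_c\rangle\big)_{|\beta|\le m}
$$
on $\PP^*$. Its entries are tame and analytic. By (\ref{eq:jets}), its kernel contains $T^*_{z(c)}N$, with equality at $c_*$. Thus the maximal rank of $G$ is $\kappa:=\operatorname{codim}N$. It is attained on a dense open tame set $U'\subset U$, on which $\ker G(c)=T^*_{z(c)}N$.

\step2 Choose a Euclidean structure on $\PP^*$ and let $g(c)$ be the $\kappa$-th largest singular value of $G(c)$. It is continuous, tame and positive on $U'$. For $c\in U'$, the $m$-jet of $W$ satisfies
$$
 |j^mW(c)|=|G(c)T^*_{z(c)}e|\ge g(c)\dist\big(T^*_{z(c)}e,T^*_{z(c)}N\big)
 \ge\frac{g(c)\dist(e,N)}{\|T^*_{-z(c)}\|}.
$$
Both $1/g$ and $\|T^*_{-z}\|\le C(1+|z|)^d$ are moderate on $U'_\delta$. Hence $1/|j^mW|$ is moderate on $U'_\delta$, and so is $|j^{m+1}W|$.

\step3 Cover $U'_{2\delta}$ by $O(\delta^{-s})$ cubes contained in $U'_\delta$, and apply lemma \ref{lem:pyartli} in each of them. By (T3), $|U\setminus U'_{2\delta}|=O(\delta)$. Therefore
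$$
 \big|\{|W|<t\}\big|\le C\delta+\delta^{-A}t^{1/m}
$$
for some $A$. For small $t$, the choice $\delta^{A+1}=t^{1/m}$ proves the theorem. For the other values of $t$ it suffices to increase $C$.
\end{proof}

\section{Liouville tori near the singular fibers}\label{sec:tori}

In this section we estimate the periods, the angle coordinates and the frequencies of a proper analytic integrable system.

By the Morrey--Grauert theorem, we may view $M$ as a closed analytic submanifold of a Euclidean space. After enlarging $K$, we may assume that $K=F^{-1}(Q)$, where $Q\subset V$ is a finite union of closed cubes. Then $K$ is compact, and the restrictions of $F$, $H$ and $\Pi$ to $K$ are tame. From now on, constants may depend on these data, but not on $\delta$ or on the torus under consideration.

\subsection{The periods}
At a point outside $\Sigma$, the kernel of $\Pi$ has dimension $s-r$. The commuting vector fields $\X_{f_1},\dots,\X_{f_s}$ therefore span the tangent space of the fiber of $F$ at this point.

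\begin{prop}\label{prp:periods}
There is a compact tame set $Z\subset Q$ with empty interior, containing $\p Q$, such that every connected component $\TT$ of $K\setminus F^{-1}(Z)$ has the following properties.
\begin{enumerate}
\item $U:=F(\TT)$ is a component of $Q\setminus Z$, and $F:\TT\to U$ is a topologically trivial fibration by Liouville tori;
\item After renumbering, $\X_{f_1},\dots,\X_{f_r}$ are independent on $\TT$;
\item The period lattice of the action $\Phi$ of $\R^r$ which they generate is $\Lambda(c)\Z^r$ above $c\in U$, where the entries of the matrix $\Lambda$ are logarithmic on $U$.
\end{enumerate}
Moreover, there are $b,C>0$ such that
\begin{equation}\label{eq:near}
 \vol\{x\in K\mid\dist(F(x),Z)<\delta\}\le C\delta^b.
\end{equation}
\end{prop}

There are finitely many such components $\TT$. We call them \emph{families}.

\begin{proof}
We start with $Z=\p Q\cup F(\Sigma\cap K)$ and enlarge it finitely many times by closed nowhere dense tame sets. By (T4) we obtain (1), with a tame trivialization.

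On a given $\TT$, renumber the $f_i$ so that $\X_{f_1}\wedge\dots\wedge\X_{f_r}$ does not vanish identically. This $r$-vector field is analytic and invariant under all the flows. Its zero set is thus a union of tori, lying above a nowhere dense tame subset of $U$. Adding the closure of this subset to $Z$ gives (2).

On each torus, let $\alpha$ be the $\R^r$-valued $1$-form dual to $\X_{f_1},\dots,\X_{f_r}$. It is closed, and integrating it identifies the first homology group of the torus with the period lattice. The tame trivialization provides continuous tame families of loops $\gamma_j(c,\cdot)$, for $j=1,\dots,r$, which form a basis of the homology of the torus above $c$. The coordinates of a continuous tame loop are piecewise monotone and piecewise $C^1$, so its velocity is integrable. By (T5), the periods
$$
 \lambda_j(c):=\int_0^1\alpha\big(\p_y\gamma_j(c,y)\big)\,dy
$$
are constructible. After one more enlargement of $Z$ they are logarithmic. We take them as the columns of $\Lambda$.

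Finally, $F$ is a submersion on a dense open set, so the compact tame set $F^{-1}(Z)$ has empty interior. If it is empty, (\ref{eq:near}) is clear. Otherwise (T2) gives $\dist(x,F^{-1}(Z))^A\le C\dist(F(x),Z)$ on $K$, and (\ref{eq:near}) follows from (T3).
\end{proof}

\subsection{Angle coordinates of moderate size}
We fix a complexification $M^\C$ of a neighborhood of $K$, to which $\Pi$, $F$ and $H$ extend holomorphically. All estimates are made in a fixed finite atlas.

\begin{prop}\label{prp:angles}
There is an $A$ with the following property. Let $\TT$ be a family above $U$, let $c_0\in U_\delta$ and let $\rho:=\delta^A$. Then there is a local biholomorphism
$$
 \phi:\{(\theta,c)\in\C^r/\Z^r\times\C^s\mid |\im\theta|<\rho,\ |c-c_0|<\rho\}\to M^\C
$$
such that
\begin{enumerate}
\item $F(\phi(\theta,c))=c$, and for real $c$ the map $\phi(\cdot,c)$ is a diffeomorphism from $\T^r$ to the torus of $\TT$ above $c$;
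\item The brackets $\{c_i,c_j\}$ of the pulled-back Poisson structure vanish, while $\{\theta_j,c_i\}$ and $H\circ\phi$ depend only on $c$;
\item $d\phi$, $(d\phi)^{-1}$, $H\circ\phi$ and the brackets of the coordinates are bounded by $1/\rho$.
\end{enumerate}
\end{prop}
\begin{proof}
We use the inverse function theorem in the following form, which results from Cauchy's estimates and the contraction principle. Suppose that a holomorphic map is moderate on a polydisc of moderate radius, and that the inverse of its differential at the center is moderate. Then it is injective on a concentric polydisc of moderate radius, on which its differential and the inverse of its differential are moderate. The image of this polydisc contains a ball of moderate radius around the image of the center.

Let $T\subset\TT$ be the torus above $c_0$.

\step1 Every point of $T$ is the center of a flow box of moderate size.

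The Gram determinants of $df_1,\dots,df_s$ and of $\X_{f_1},\dots,\X_{f_r}$ are continuous, tame and positive on $\TT$. Since $\TT\cap F^{-1}(U_\delta)$ is compact, their inverses are moderate on it, by (T2). For $x\in T$, we complete $F$ by $r$ real linear coordinates and invert the resulting map. This gives a holomorphic section $\sigma_x$ of $F$, real for real $c$, with $\sigma_x(c_0)=x$, defined on a polydisc of moderate radius. We fix one such section for each $x$.

The action $\Phi$ extends to small complex times, and we put
$$
 \psi_x(t,c):=\Phi^t(\sigma_x(c)).
$$
We have $F\circ\psi_x(t,c)=c$ and $\p_{t_i}\psi_x=\X_{f_i}$, so the inverse of $d\psi_x$ at $(0,c_0)$ is moderate. Hence there are moderate radii $\eta,\eta'\le\delta$, independent of $x$, such that $\psi_x$ is injective on $\{|t|<\eta,\ |c-c_0|<\eta\}$ and its image contains the ball of radius $\eta'$ around $x$. On this polydisc, $d\psi_x$ and its inverse are moderate.

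\step2 Let $x_0\in T$ and let $t\in\R^r$ be moderate. Then the map $(t',c)\mapsto\Phi^{t'}(\sigma_{x_0}(c))$ extends holomorphically to a polydisc of moderate radius around $(t,c_0)$, with moderate differential and inverse differential.

Choose a moderate integer $N$ such that $|t|/N<\eta$ and such that consecutive points $x_j:=\Phi^{jt/N}(x_0)$ are at distance less than $\eta'/2$. For $c$ in a polydisc of moderate radius, independent of $j$, the point $\sigma_{x_{j+1}}(c)$ lies in the image of $\psi_{x_j}$. Therefore
$$
 \sigma_{x_{j+1}}(c)=\Phi^{\tau_j(c)}(\sigma_{x_j}(c)),
$$
where $\tau_j$ is holomorphic, real for real $c$, and satisfies $|\tau_j|<1$ and $\tau_j(c_0)=t/N$. The sum $\tau:=\tau_0+\dots+\tau_{N-1}$ is bounded by $N$, and $\tau(c_0)=t$. By Cauchy's estimates, $d\tau$ is moderate and $|\tau-t|<\eta/2$ on a smaller polydisc of moderate radius. For real $c$ in this polydisc and real $t'$ with $|t'-t|<\eta/2$, we have
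\begin{equation}\label{eq:extension}
 \Phi^{t'}(\sigma_{x_0}(c))=\psi_{x_N}\big(t'-\tau(c),c\big).
\end{equation}
The right-hand side is the required extension. The extensions obtained for different $t$ agree on the intersections of their polydiscs, because they agree at real points.

\step3 Construction of $\phi$.

The matrix $\Lambda(c_0)$ is moderate, since its entries are logarithmic. Apply Step 2 with $t=\lambda_j(c_0)$. Then $x_N=x_0$, so $\tau(c)$ is a period for real $c$, and it equals $\lambda_j(c)$ by continuity. Thus $\Lambda$ has a moderate holomorphic extension to a polydisc of moderate radius. By Step 1, no non-zero period of $T$ has norm less than $\eta$, so $|\det\Lambda(c_0)|\ge\eta^r$. It follows that $\Lambda^{-1}$ is also moderate on a polydisc of moderate radius.

We now put
$$
 \phi(\theta,c):=\Phi^{\Lambda(c)\theta}(\sigma_{x_0}(c)).
$$
For $\operatorname{Re}\theta\in[-1,2]^r$, Step 2 with $t=\Lambda(c_0)\operatorname{Re}\theta$ shows that $\phi$ is holomorphic when $|\im\theta|$ and $|c-c_0|$ are less than a moderate radius, with $d\phi$ and $(d\phi)^{-1}$ moderate. It is $\Z^r$-periodic at real points, hence everywhere. This gives (1) and, for $A$ large, (3).

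The vector fields $\X_{f_1},\dots,\X_{f_s}$ are tangent to the tori and invariant under $\Phi$, and $H$ is constant on the tori. This gives (2) at real points, hence everywhere.
\end{proof}

In particular, the part of $\TT$ above a measurable set $Y\subset U_\delta$ has volume at most a moderate multiple of $|Y|$.

\subsection{The frequencies}
On a family $\TT$ we have $\X_H=\sum_{i=1}^rv_i(c)\X_{f_i}$, where $v$ is tame and analytic on $U$. The frequency vector is $\nu=\Lambda^{-1}v$. In the coordinates of proposition \ref{prp:angles}, it is given by $\nu_j=\{\theta_j,H\circ\phi\}$.

\begin{prop}\label{prp:freq}
Suppose that $H$ is non-degenerate. For each family there are a logarithmic function $W\not\equiv0$ on $U$ and a constant $A$ such that
$$
 \max_{|\beta|\le r}\big|\p^\beta\langle u,\nu\rangle(c)\big|\ge\delta^A|W(c)|
$$
for all $c\in U_\delta$ and all unit vectors $u\in\R^r$.
\end{prop}
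\begin{proof}
The components of $w:=(\det\Lambda)\,\nu$ are logarithmic, by Cramer's rule. They are linearly independent over $\R$ on every open subset of $U$.

Let $d_l$ be the generic dimension of the span of the vectors $\p^\beta w$ with $|\beta|\le l$. If $d_{l+1}=d_l$, this span is constant on some open set, so that $d_l=r$. Since $d_0=1$, we get $d_{r-1}=r$. Thus there are multi-indices $\beta_1,\dots,\beta_r$, of length less than $r$, such that the logarithmic function $W:=\det(\p^{\beta_i}w_j)$ does not vanish identically.

The entries of this matrix are moderate on $U_\delta$. Hence $|W|$ is at most a moderate multiple of $\max_i|\p^{\beta_i}\langle u,w\rangle|$. The derivatives of $\det\Lambda$ are moderate too, and Leibniz' rule gives the result.
\end{proof}

\section{Persistence of the Liouville tori}\label{sec:proof}

In this section we prove theorem \ref{thm:main}, and we discuss its consequences and its limits.

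\subsection{The local theorem}
We need the following version of the KAM theorem. It is of a classical kind, but it is essential here that the smallness condition be polynomial in all the data, so we prove it in the appendix. Unit vectors refer to the norm $|u|_1:=\sum|u_i|$.

\begin{prop}\label{prp:kam}
There exist $\ell$ and $\mu_*>0$, depending only on $r$ and $s$, with the following property. Let $0<\rho\le1/2$ and $I:=[-\rho/2,\rho/2]^s$. On $\{|\im\theta|<\rho,\ |c|<\rho\}\subset\C^r/\Z^r\times\C^s$, consider a holomorphic Poisson structure and a holomorphic function $h(c)$, both real at real points. Suppose that
\begin{enumerate}
\item $\{c_i,c_j\}=0$, and $\{\theta_j,c_i\}$ depends only on $c$;
\item $h$ and the brackets of the coordinates are bounded by $1/\rho$;
\item $\nu:=\{\theta,h\}$ satisfies $\max_{|\beta|\le r}|\p^\beta\langle u,\nu\rangle|\ge\rho$ on $I$, for all unit vectors $u$.
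\end{enumerate}
Let $0<\mu\le\mu_*\rho^\ell$ and $\|P\|_{C^\ell(\T^r\times I)}\le\mu^\ell$. Then there are a compact set $E\subset I$ and a $C^1$ Poisson diffeomorphism $\Psi$ of $\T^r\times I$, equal to the identity near the boundary, such that
$$
 |I\setminus E|\le\sqrt\mu,\qquad\|\Psi-\id\|_{C^1}\le\mu.
$$
For every $c\in E$, the map $\Psi(\cdot,c)$ sends a constant Diophantine vector field on $\T^r$ to $\X_{h+P}$.
\end{prop}

\subsection{The global theorem}
We call \emph{tube} the part of a family which lies above a closed cube. We prove a refinement of theorem \ref{thm:main}, in which the perturbation only has to be small on the tubes under consideration.

\begin{thm}\label{thm:tubes}
Suppose that $H$ is non-degenerate. There are $A,b,C>0$ with the following property. For all sufficiently small $\delta$, there is a finite collection of tubes in $K$, with disjoint interiors and lying above cubes of side at most $\delta$, which covers $K$ up to volume $C\delta^b$.

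Moreover, let $K'$ be the union of some of these tubes and let $\|P\|_{C^\ell(K')}\le\delta^A$. Then there are a compact union $E\subset K'$ of Liouville tori and a $C^1$ Poisson diffeomorphism $\Psi$ of $M$, supported in $K'$, which satisfy item (1) of theorem \ref{thm:main} and
$$
 \|\Psi-\id\|_{C^1}\le\delta,\qquad\vol\big(K'\setminus\Psi(E)\big)\le\delta.
$$
\end{thm}
\begin{proof}
Choose $A_0\ge1$ such that propositions \ref{prp:angles} and \ref{prp:freq} hold with this exponent for every family. We also require that $|dW|\le\delta^{-A_0}$ on $U_\delta$, and that the part of a family above $Y\subset U_\delta$ have volume at most $\delta^{-A_0}|Y|$.

\step1 Choice of the tubes.

By theorem \ref{thm:sublevel}, there is an $A_1>0$ such that $|\{|W|<2\delta^{A_1}\}|\le\delta^{A_0+1}$ for every family and all small $\delta$. Put $\rho:=\delta^{A_0+A_1+1}$ and divide $\R^s$ into cubes of side $\rho$. In each family, we keep the tubes above those cubes which contain a point of $U_{2\delta}$ where $|W|\ge2\delta^{A_1}$. There are $O(\rho^{-s})$ such tubes.

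A point of $K$ which is not covered lies either above the $2\delta$-neighborhood of $Z$, or above $U_\delta\cap\{|W|<2\delta^{A_1}\}$ in some family. By (\ref{eq:near}) and the choice of $A_1$, these points have volume $O(\delta^b)$ for some $b>0$.

For small $\delta$, each cube which we keep is contained in $U_\delta$, and $|W|\ge\delta^{A_1}$ on it. Apply proposition \ref{prp:angles} at its center and restrict $\phi$ to the radius $\rho$. Then hypotheses (1) and (2) of proposition \ref{prp:kam} hold. Hypothesis (3) follows from proposition \ref{prp:freq}, since $\delta^{A_0+A_1}\ge\rho$.

\step2 Perturbation.

Put $\mu:=\delta^{A_2}$, where $A_2$ is so large that $\mu\le\mu_*\rho^\ell$. By Cauchy's estimates, the derivatives of $\phi$ up to order $\ell$ are moderate on the tube. Hence $\|P\circ\phi\|_{C^\ell}\le\mu^\ell$ on each tube of $K'$, provided that $A$ is large in terms of $A_2$.

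Proposition \ref{prp:kam} now gives a set of tori and a diffeomorphism in each tube of $K'$. These diffeomorphisms are the identity near the boundaries of the tubes, so together they define a Poisson diffeomorphism $\Psi$ of $M$. We let $E$ be the union of the tori. Transporting the estimates by $\phi$ and summing over the tubes, we find
$$
 \|\Psi-\id\|_{C^1}\le\delta^{-A_3}\mu,\qquad\vol(K'\setminus E)\le\delta^{-A_3}\sqrt\mu,
$$
where $A_3$ does not depend on $A_2$. For $A_2$ large, both quantities are less than $\delta/2$ and the Jacobian of $\Psi$ is less than $2$. Since $\Psi(K')=K'$, the result follows.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:main}]
We take for $\ell$ the largest of the integers given by proposition \ref{prp:kam} for $r+s=n$. Suppose first that $H$ is non-degenerate. For small $\eps$, we apply theorem \ref{thm:tubes} with $\delta=\eps^{1/A}$ to the union of all the tubes. This gives the result, with $a=\min(b,1)/A$. For the other values of $\eps$, we take $E=\emptyset$ and $\Psi=\id$, and increase $C$.

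Suppose now that $H$ is degenerate, and choose a torus in an open family on which the frequencies lie in a hyperplane. By the action-angle theorem for Poisson manifolds \cite[Th.\ 1.1]{LMV}, a neighborhood of this torus has coordinates $\theta\in\T^r$, $p\in\R^r$ and $z\in\R^{s-r}$, with $(p,z)$ in a ball around $0$, such that $\Pi=\sum\p_{\theta_i}\wedge\p_{p_i}$ and the Liouville tori are the level sets of $(p,z)$. Then $H=h(p,z)$, and $\langle u,\p_ph\rangle\equiv0$ near $0$ for some $u\ne0$.

Choose non-zero rational vectors $u_j\to u$ and linear maps $L_j\to\id$ with $L_ju_j=u$. The function $h_j(p,z):=h(L_jp,z)$ satisfies $\langle u_j,\p_ph_j\rangle\equiv0$. Put $P_j:=\zeta\cdot(h_j-h)$, where $\zeta(p,z)$ is a fixed function with small support, equal to $1$ on an open ball around $0$. Let $O$ be the union of the tori above this ball. Then $P_j\to0$ with all derivatives. Every orbit of $H+P_j$ which meets $O$ lies in a torus of dimension less than $r$, so it cannot be dense in an $r$-torus.
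\end{proof}

\subsection{Degenerate equilibria}
KAM theory near an equilibrium usually starts from a Birkhoff normal form, and so requires conditions on the linear part. No such condition is needed in the following result.

\begin{cor}\label{cor:equilibria}
Let $F$ be an analytic integrable system near the origin of the symplectic space $\R^{2r}$, such that the origin is an isolated point of $F^{-1}(0)$. Let $H$ be a non-degenerate analytic function in involution with the components of $F$. For every $k$ there is an $N$ with the following property. If a smooth function has the same $N$-jet as $H$ at the origin, then its invariant Diophantine Lagrangian tori fill the ball $B_t$ of radius $t$ around the origin up to volume $O(t^k)$, as $t\to0$.
\end{cor}

For $k>2r$, the tori thus have density one at the origin.

\begin{proof}
Choose a closed ball $B$ around the origin in which $F$ has no other zero, and an open ball $V$ around $0$ which misses $F(\p B)$. Let $M$ be the component of $B\cap F^{-1}(V)$ which contains the origin. Then $F:M\to V$ is a proper system. We take for $Q$ a cube centered at $0$. By (T2), $|x|^\kappa\le C|F(x)|$ on $K$, for some $\kappa>0$.

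Apply theorem \ref{thm:tubes} with $\delta=t^{k'}$, where $k'\ge1$ and $k'\min(b,1)\ge k$. Let $K'$ be the union of the tubes which meet $B_t$. On $K'$ we have $|F|=O(t)$, hence $|x|=O(t^{1/\kappa})$. If the $N$-jet of $P$ vanishes at the origin, then $\|P\|_{C^\ell(K')}=O(t^{(N-\ell)/\kappa})$. For $N>\ell+\kappa k'A$ and small $t$, this is less than $\delta^A$. The tori of $H+P$ then cover $B_t$ up to volume $C\delta^b+\delta=O(t^k)$.
\end{proof}

\subsection{A counterexample}
We end by showing that the dependence of $a$ on the system, and the assumption of analyticity, cannot be removed.

\begin{example}\label{ex}
On $\T\times\R$, with its standard symplectic structure, let $F=H=h(p)$. Here $h$ is even and vanishes at $0$, and $h'>0$ for $p>0$. Thus $H$ is non-degenerate, and the circle $p=0$ is a singular fiber. We restrict the system to a neighborhood of this fiber, and take $P=\eps\cos2\pi\theta$.

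The set $\{H+P<\eps\}$ is an invariant disc. It contains the set where $h(p)<\eps$ and $\cos2\pi\theta<0$, so its area is at least the positive number $h^{-1}(\eps)$. The circles $\Psi(T)$ of theorem \ref{thm:main} are non-contractible periodic orbits, hence they miss this disc.

For $h(p)=p^{2m}$, it follows that $a\le1/(2m)$. For the smooth function $h(p)=e^{-1/p^2}$, the area is at least $|\log\eps|^{-1/2}$, and no power law holds. Notice that the disc is filled with new invariant circles: the example, like the theorem, concerns the tori which continue those of the unperturbed system.
\end{example}

\section{Appendix: proof of the local theorem}

We prove proposition \ref{prp:kam} by Arnold's iteration \cite{Ar}, combined with Moser's analytic smoothing. Resonances are removed as in \cite{Ru}.

\step1 Notation.

Put $p:=r(r+3)$, $q:=p+3$ and $\ell:=3B$, where $B$ is a large integer. The letter $N$ stands for exponents which depend on $r$ and $s$, but not on $B$. Finitely many of them occur. We choose $B$ much larger than all of them, and then $\mu_*$ sufficiently small. In particular, all factors of the form $C\rho^{-N}$ below are less than $1/\mu$. For $j\ge0$, let
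$$
 \mu_j:=\mu^{(3/2)^j},\qquad\eps_j:=\mu_j^B,\qquad\sigma_j:=\mu_j^{1/2},\qquad r_j:=\mu_j^{2q/3}.
$$
Thus $r_{j+1}=\mu_j^q\le r_j/8$ and $\sigma_{j+1}\le\sigma_j/8$.

We extend $P$ to $\T^r\times\R^s$, with $C^\ell$ norm at most $C\rho^{-\ell}\mu^\ell\le\mu^{\ell-1}$. The Jackson--Moser--Zehnder lemma \cite{Sa} provides entire functions $S_tP$, real at real points and periodic in $\theta$, which tend to $P$ in $C^1$ as $t\to0$. For $0<t'\le t\le1$, they satisfy
$$
 |S_tP|\le C\|P\|_{C^\ell},\qquad|S_tP-S_{t'}P|\le C\|P\|_{C^\ell}\,t^\ell
$$
on $\{|\im(\theta,c)|\le t'\}$, where $C=C(r,s,\ell)$. Put $P^j:=S_{2\sigma_j}P$. Then $|P^0|\le\eps_0$ for $|\im(\theta,c)|\le2\sigma_0$, and
\begin{equation}\label{eq:smoothing}
 |P^{j+1}-P^j|\le\eps_{j+1}/2\qquad\hbox{for }|\im(\theta,c)|\le2\sigma_{j+1}.
\end{equation}

Let $E_{-1}:=\{c\in I\mid\dist(c,\p I)\ge\mu\}$. We construct decreasing compact sets $E_j$, and holomorphic Poisson maps $\Theta_j$, real at real points, from
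$$
 D_j:=\{|\im\theta|<\sigma_j,\ \dist(c,E_{j-1})<r_j\}
$$
to $D_0$. They will satisfy $\|d\Theta_j\|\le\prod_{i<j}(1+\mu_i)\le2$ and
\begin{equation}\label{eq:induction}
 (h+P^j)\circ\Theta_j=h_j(c)+R_j(\theta,c),\qquad|R_j|\le\eps_j\hbox{ on }D_j.
\end{equation}
Here $h_j=h+\sum_{i<j}[R_i]$, where $[\,\cdot\,]$ is the average over $\theta$. We start with $\Theta_0=\id$.

\step2 The inductive step.

Suppose that (\ref{eq:induction}) holds up to the index $j$, and put $\nu^j:=\{\theta,h_j\}$. By hypothesis (1), $\nu^j$ depends only on $c$ and $\X_{h_j}=\langle\nu^j,\p_\theta\rangle$. By Cauchy's estimates,
\begin{equation}\label{eq:increments}
 |\p^\beta(\nu^{i+1}-\nu^i)|\le\eps_i\mu_i^{-N}\qquad(i<j,\ |\beta|\le r+1)
\end{equation}
on the complex $r_i/2$-neighborhood of $E_{i-1}$. In particular, $\|d\nu^j\|\le1/\mu$ on the $r_j/2$-neighborhood of $E_{j-1}$. We define
$$
 E_j:=\big\{c\in E_{j-1}\bigm|\,|\langle k,\nu^j(c)\rangle|\ge\mu_j^p\hbox{ for all }k\in\Z^r,\ 0<|k|_1\le1/\mu_j\big\}.
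$$
For $1\le\lambda\le4$, put
$$
 Y^\lambda:=\{|\im\theta|<\lambda\sigma_j/8,\ \dist(c,E_j)<\lambda r_{j+1}\},
$$
so that $D_{j+1}\subset Y^1\subset Y^4\subset D_j$. On $Y^4$, the above divisors are at least $\mu_j^p-4\mu_j^{q-2}\ge\mu_j^p/2$ in absolute value.

Write $R_j=[R_j]+R'+R''$, where $R'$ consists of the Fourier modes with $0<|k|_1\le1/\mu_j$. The Fourier coefficients satisfy $|R_{j,k}|\le\eps_je^{-2\pi|k|_1\sigma_j}$. Since $\sigma_j/\mu_j=\mu_j^{-1/2}$, we have $|R''|\le\eps_j^2$ on $Y^4$. The function
$$
 \chi_j:=\sum_{0<|k|_1\le1/\mu_j}\frac{R_{j,k}(c)}{2\pi i\langle k,\nu^j(c)\rangle}\,e^{2\pi i\langle k,\theta\rangle}
$$
is real at real points and solves $\{\chi_j,h_j\}=R'$. Both $\chi_j$ and $R'$ are bounded by $\eps_j\mu_j^{-N}$ on $Y^4$. By Cauchy's estimates, the flow $\Phi_j^t$ of $\chi_j$ maps $Y^1$ into $Y^2$ for $0\le t\le1$, and $\|d\Phi_j^1\|\le1+\mu_j$.

Put $\Theta_{j+1}:=\Theta_j\circ\Phi_j^1$ and $G:=\{h_j+R_j,\chi_j\}=-R'+\{R_j,\chi_j\}$. Taylor's formula gives
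$$
 (h_j+R_j)\circ\Phi_j^1=h_{j+1}+R''+\{R_j,\chi_j\}+\int_0^1(1-t)\{G,\chi_j\}\circ\Phi_j^t\,dt.
$$
On $Y^1$, the sum of the last three terms is bounded by $\eps_j^2\mu_j^{-N}\le\eps_{j+1}/2$.

Every point of $D_{j+1}$ is joined to its real part by a segment in $D_{j+1}$, of length less than $\sigma_{j+1}$. Hence $|\im\Theta_{j+1}|\le2\sigma_{j+1}$. By (\ref{eq:smoothing}), the term $(P^{j+1}-P^j)\circ\Theta_{j+1}$ is also bounded by $\eps_{j+1}/2$. This proves (\ref{eq:induction}) for $j+1$.

\step3 The measure of $E:=\bigcap E_j$.

Choose smooth functions $\zeta_j$ on $\R^s$, equal to $1$ on the $2r_{j+1}$-neighborhood of $E_j$ and supported in its $3r_{j+1}$-neighborhood, with $|\p^\beta\zeta_j|\le C_\beta r_{j+1}^{-|\beta|}$. The map
$$
 \tilde\nu^j:=\nu+\sum_{i<j}\zeta_i\cdot(\nu^{i+1}-\nu^i)
$$
is smooth on $I$ and agrees with $\nu^j$ on $E_{j-1}$. By (\ref{eq:increments}), $\|\tilde\nu^j-\nu\|_{C^{r+1}}\le\rho/2$.

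By hypotheses (2) and (3), lemma \ref{lem:pyartli} applies to $\langle k,\tilde\nu^j\rangle/|k|_1$, with $m=r$ and $L=C\rho^{-r-4}$. There are at most $(3/\mu_j)^r$ relevant vectors $k$, so that
$$
 |E_{j-1}\setminus E_j|\le(3/\mu_j)^r\,\mu^{-1}\mu_j^{p/r}\le\mu_j.
$$
Therefore $|I\setminus E|\le2s\mu+\sum\mu_j\le\sqrt\mu$.

\step4 Convergence.

Let $\Psi_j$ be the time-one map of the real Hamiltonian $\zeta_j\chi_j$. It is a Poisson diffeomorphism of $\T^r\times I$, equal to the identity within distance $\mu/2$ of the boundary. It agrees with $\Phi_j^1$ at the real points of $D_{j+1}$, and
$$
 \|\Psi_j-\id\|_{C^2}\le\eps_j\mu_j^{-N}\le\mu_j^2.
$$
The compositions $\Psi_0\circ\dots\circ\Psi_{j-1}$ are thus bounded in $C^2$ and form a Cauchy sequence in $C^1$. Their limit $\Psi$ is a Poisson diffeomorphism with $\|\Psi-\id\|_{C^1}\le\mu$.

These compositions agree with $\Theta_j$ at the real points of $D_j$. For $c\in E$, (\ref{eq:induction}) therefore gives
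$$
 \X_{h+P^j}\circ\Theta_j=d\Theta_j\big(\langle\nu^j(c),\p_\theta\rangle+\X_{R_j}\big)\qquad\hbox{on }\T^r\times\{c\},
$$
where $|\X_{R_j}|\le\eps_j\mu_j^{-N}$. By (\ref{eq:increments}), $\nu^j(c)$ has a limit $\nu^\infty$, and $|\nu^\infty-\nu^j(c)|\le\mu_j^{p+2}$. Passing to the limit, we see that $\Psi(\cdot,c)$ sends the constant vector field $\nu^\infty$ to $\X_{h+P}$.

Finally, let $k\ne0$ and let $j$ be minimal such that $|k|_1\le1/\mu_j$. Then $\mu_j\ge\mu|k|_1^{-3/2}$, so that
$$
 |\langle k,\nu^\infty\rangle|\ge\mu_j^p-\mu_j^{p+1}\ge\tfrac12\,\mu^p\,|k|_1^{-3p/2}.
$$
Hence $\nu^\infty$ is Diophantine. \qed

\begin{thebibliography}{99}

\bibitem{Ar} V. I. Arnold, \emph{Proof of a theorem of A. N. Kolmogorov on the invariance of quasi-periodic motions under small perturbations of the Hamiltonian}, Russian Math. Surveys 18 (1963), no. 5, 9--36.

\bibitem{BC1} L. Biasco and L. Chierchia, \emph{Complex Arnol'd--Liouville maps}, Regul. Chaotic Dyn. 28 (2023), 395--424.

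\bibitem{BC2} L. Biasco and L. Chierchia, \emph{Singular KAM theory}, preprint (2023).

\bibitem{BCFT} H. Broer, R. Cushman, F. Fass\`o and F. Takens, \emph{Geometry of KAM tori for nearly integrable Hamiltonian systems}, Ergodic Theory Dynam. Systems 27 (2007), 725--741.

\bibitem{CM} R. Cluckers and D. J. Miller, \emph{Stability under integration of sums of products of real globally subanalytic functions and their logarithms}, Duke Math. J. 156 (2011), 311--348.

\bibitem{CLR} G. Comte, J.-M. Lion and J.-P. Rolin, \emph{Nature log-analytique du volume des sous-analytiques}, Illinois J. Math. 44 (2000), 884--888.

\bibitem{DM} L. van den Dries and C. Miller, \emph{Geometric categories and o-minimal structures}, Duke Math. J. 84 (1996), 497--540.

\bibitem{Du} J. J. Duistermaat, \emph{On global action-angle coordinates}, Comm. Pure Appl. Math. 33 (1980), 687--706.

\bibitem{Kn} H. Kn\"orrer, \emph{Singular fibres of the momentum mapping for integrable Hamiltonian systems}, J. Reine Angew. Math. 355 (1985), 67--107.

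\bibitem{LMV} C. Laurent-Gengoux, E. Miranda and P. Vanhaecke, \emph{Action-angle coordinates for integrable systems on Poisson manifolds}, Int. Math. Res. Not. (2011), 1839--1869.

\bibitem{MNT} A. G. Medvedev, A. I. Neishtadt and D. V. Treschev, \emph{Lagrangian tori near resonances of near-integrable Hamiltonian systems}, Nonlinearity 28 (2015), 2105--2130.

\bibitem{Nei} A. I. Neishtadt, \emph{Estimates in the Kolmogorov theorem on conservation of conditionally periodic motions}, J. Appl. Math. Mech. 45 (1981), 766--772.

\bibitem{Po} J. P\"oschel, \emph{Integrability of Hamiltonian systems on Cantor sets}, Comm. Pure Appl. Math. 35 (1982), 653--696.

\bibitem{Py} A. S. Pyartli, \emph{Diophantine approximations on submanifolds of Euclidean space}, Funct. Anal. Appl. 3 (1969), 303--306.

\bibitem{Ru} H. R\"ussmann, \emph{Invariant tori in non-degenerate nearly integrable Hamiltonian systems}, Regul. Chaotic Dyn. 6 (2001), 119--204.

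\bibitem{Sa} D. A. Salamon, \emph{The Kolmogorov--Arnold--Moser theorem}, Math. Phys. Electron. J. 10 (2004), paper 3.

\bibitem{Se} M. B. Sevryuk, \emph{KAM-stable Hamiltonians}, J. Dynam. Control Systems 1 (1995), 351--366.

\bibitem{Va} A. N. Varchenko, \emph{Estimate of the number of zeros of an Abelian integral depending on a parameter and limit cycles}, Funct. Anal. Appl. 18 (1984), 98--108.

\bibitem{YC} Y. Yomdin and G. Comte, \emph{Tame geometry with application in smooth analysis}, Lecture Notes in Math. 1834, Springer, 2004.

\bibitem{Z1} N. T. Zung, \emph{Kolmogorov condition for integrable systems with focus-focus singularities}, Phys. Lett. A 215 (1996), 40--44.

\bibitem{Z2} N. T. Zung, \emph{Kolmogorov condition near hyperbolic singularities of integrable Hamiltonian systems}, Regul. Chaotic Dyn. 12 (2007), 680--688.

\bibitem{Z3} N. T. Zung, \emph{Singularities of integrable dynamical systems: a survey from a personal perspective}, arXiv:2612.50208.

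\end{thebibliography}

\end{document}
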